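\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\moniker}[1]{{\em (#1)}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\act}{act}
\def\one{\mathbf{1}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\eps{\epsilon}

\begin{document}

\title[Mode locking above the threshold]{Mode locking above the threshold: the devil's staircase of the fixed-energy sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2003, Bagnoli, Cecconi, Flammini and Vespignani observed that the activity of the fixed-energy sandpile on the torus, as a function of its density, resembles a devil's staircase. We prove that this mode locking occurs in every dimension $d\geq2$, for i.i.d.\ initial conditions containing an arbitrarily small amount of two-sided geometric noise. For every rational $p/q\in(0,1)$, with probability tending to one the activity is exactly $p/q$ on an interval of densities whose length does not shrink with the size of the torus. Every subsequential limit of the activity curve is deterministic and continuous. In particular the activity does not jump at the threshold.

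The mechanism is local. On any graph of bounded degree in which each vertex lies on a cycle of length $\ell$, we obtain stairs at all multiples of $1/\ell$ between $0$ and $1$.
\end{abstract}

\maketitle

\section{Introduction}

What does a sandpile do once it can no longer come to rest? Levine \cite{L15} studies the fixed-energy sandpile at its threshold, the moment when it first fails to stabilize. Beyond that moment lies the active phase. Its order parameter is the \emph{activity}, the long-run fraction of time steps at which a site topples.

One might expect the activity to rise smoothly with the density of sand. Simulations on the square torus by Bagnoli, Cecconi, Flammini and Vespignani \cite{BCFV} show something else: plateaus at rational heights, with smaller plateaus appearing under magnification. Their data did not decide whether the curve is continuous, even at the threshold. Call a function a \emph{devil's staircase} if it is continuous, nondecreasing, nonconstant, and locally constant on a dense open set. The experiments suggest the following.

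\begin{conjecture}\label{c.bcfv}
\moniker{after Bagnoli, Cecconi, Flammini, Vespignani \cite{BCFV}}
As the size of the torus tends to infinity, the activity as a function of the density tends to a devil's staircase.
\end{conjecture}

Levine \cite{L11} proved such a statement on the complete graph, by identifying the activity with the rotation number of a circle map, and asked for an explanation of mode locking on other graphs. Kiss, Levine and T\'othm\'er\'esz \cite{KLT} treated dense random graphs and graphons. Both are mean-field results. On the torus, the published results we know of give three stairs: the two trivial ones, and the stair of height $1/2$, which Wang and Lannan \cite{WL} recently established on all graphs. Mode locking has also been studied in the closely related models of charge density waves \cite{MBLS}.

We prove that there is a stair at every rational height and that the curve has no jumps. Our theorem falls short of Conjecture~\ref{c.bcfv} in two respects. The initial condition must contain some noise of both signs, although the amount can be arbitrarily small. And we show that every subsequential limit is a devil's staircase, but not that the limit is unique.

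\subsection{Outline}
The main result is Theorem~\ref{t.main}. It is deduced from an inequality valid on general graphs, Theorem~\ref{t.cycles}, and a sharp threshold statement, Proposition~\ref{p.sharp}. The key step is deterministic: Proposition~\ref{p.plant} converts a pivotal chip into a pivotal cycle by a bounded change to the sandpile.

\subsection{Parallel toppling; Activity}
Let $G=(V,E)$ be a finite connected simple graph, with Laplacian
\[ \Delta u(x)=\sum_{y\sim x}\big(u(y)-u(x)\big). \]
A \emph{sandpile} is a function $s:V\to\Z$, and $|s|=\sum_x s(x)$. Negative values are allowed, as in \cite{L15}. Two sandpiles are \emph{equivalent} if they differ by $\Delta v$ for some $v:V\to\Z$.

At each time step, every vertex $x$ holding at least $\deg(x)$ chips topples once, sending one chip to each neighbor. The number of topplings in the first $k$ steps is $u_k=\Phi_s^k(0)$, where
\[ \Phi_s(u)=u+\one\{s+\Delta u\geq\deg\}. \]
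The \emph{activity} of $s$ is
\[ \act(s)=\lim_{k\to\infty}\frac{u_k(x)}{k}. \]
The limit exists and is the same for all $x$ (Lemma~\ref{l.basics}). It vanishes exactly when $s$ is stabilizable.

\subsection{The driven pile}
Starting from a random sandpile $s_0$, drop chips on the vertices according to independent Poisson processes of rate one, independent of $s_0$. Let $s_\lambda$ be $s_0$ plus the chips dropped by time $\lambda$. Equivalent sandpiles have equal activity, so it makes no difference whether we topple between additions. For our purposes $(s_\lambda)$ is therefore the closed chain of \cite{L15} in continuous time, continued past its threshold
\[ \tau=\inf\{\lambda\geq0 : \act(s_\lambda)>0\}. \]

Fix $0<\rho<1$. By \emph{$\rho$-noise} we mean independent random variables $\xi(x)$ with
\[ \PP(\xi(x)=j)=\frac{1-\rho}{1+\rho}\,\rho^{|j|},\qquad j\in\Z. \]
When $\rho$ is small, the noise vanishes at all but a fraction of about $2\rho$ of the sites.

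\subsection{Main theorem}
Let $G$ be the torus $\Z_N^d$ with $d\geq2$. Take
\begin{equation}\label{e.initial}
s_0=h+\xi,
\end{equation}
where $\xi$ is $\rho$-noise and $h$ is an independent i.i.d.\ sandpile, whose one-site law does not depend on $N$ and satisfies
\[ \EE\rho^{-|h(0)|}<\infty,\qquad \zeta_0:=\EE h(0)<d. \]
For example, $h$ can be any constant less than $d$. The choice $h\equiv0$ is a small perturbation of the experiment in \cite{BCFV}. The activity at density $\zeta\geq\zeta_0$ is the random variable
\[ A_N(\zeta)=\act(s_{\zeta-\zeta_0}). \]

\begin{theorem}\label{t.main}
There is a constant $C=C(d,\rho)$ for which the following hold.
\begin{enumerate}
\item[(a)] For all integers $0<p<q$ there are deterministic intervals $I_N$ of length $e^{-Cq}$ such that
\[ \PP\big\{A_N(\zeta)=p/q\text{ for all }\zeta\in I_N\big\}\to1 \qquad\text{as }N\to\infty. \]
\item[(b)] Every sequence of sizes $N\to\infty$ has a subsequence along which
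\[ \sup_{\zeta\geq\zeta_0}|A_N(\zeta)-\cA(\zeta)|\to0 \qquad\text{in probability,} \]
for a deterministic devil's staircase $\cA$. This function equals $0$ for $\zeta\leq d$, equals $1$ for $\zeta\geq3d-1$, and equals $p/q$ on an interval of length at least $e^{-Cq}$ for all integers $0<p<q$.
\end{enumerate}
\end{theorem}

The initial condition is held fixed while $N\to\infty$. We do not send it to $-\infty$, and we do not assume that the pile has mixed. The positions of the stairs may remember the initial condition, but their presence does not depend on $h$.

\subsection{Continuity of the transition}
Part (a) bounds the activity just above the threshold, with no passage to a subsequence.

\begin{corollary}\label{c.continuous}
For each $q\geq2$, as $N\to\infty$,
\[ \PP\big\{\act(s_{\tau+e^{-Cq}})\leq1/q\big\}\to1. \]
\end{corollary}

Thus a small excess density $\delta$ produces activity $O(1/\log(1/\delta))$. This rules out, for the initial conditions \eqref{e.initial}, the discontinuous transition left open in \cite{BCFV}.

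The same paper reports that individual runs scatter around the mean activity. The scatter is an effect of finite size.

\begin{corollary}\label{c.selfaverage}
As $N\to\infty$, $\sup_\zeta|A_N(\zeta)-\EE A_N(\zeta)|\to0$ in probability.
\end{corollary}

\subsection{Short cycles make stairs}
The existence of stairs needs neither symmetry nor independence.

\begin{definition}
A random sandpile $s_0$ is \emph{$\rho$-tolerant} if
\[ \PP(s_0=\eta\pm\delta_x)\geq\rho\,\PP(s_0=\eta) \]
for every sandpile $\eta$ and every vertex $x$. Here $\delta_x$ is a single chip at $x$.
\end{definition}

The $\rho$-noise is $\rho$-tolerant, and the property survives the addition of any independent sandpile. So \emph{every} initial condition becomes tolerant after a small perturbation.

\begin{theorem}\label{t.cycles}
Let $G$ have maximum degree at most $D$, and suppose that every vertex lies on a cycle of length $\ell\geq3$. Let $s_0$ be $\rho$-tolerant. There is a constant $c=c(D,\ell,\rho)>0$ such that for all $a\in\{\frac1\ell,\dots,\frac{\ell-1}{\ell}\}$ and all $\lambda\geq0$,
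\begin{equation}\label{e.shift}
\PP\{\act(s_{\lambda+c})>a\}\leq\PP\{\act(s_\lambda)\geq a\}.
\end{equation}
Consequently, the expected length of the set of times $\lambda$ with $\act(s_\lambda)=a$ is at least $c\,\PP\{\act(s_0)<a\}$.
\end{theorem}

The constant does not depend on the number of vertices. The theorem suggests why mode locking is so common, and it is consistent with the absence of a staircase on trees and long cycles \cite{BG,DA,L11}.

\subsection{Idea of the proof}
A sandpile has activity at least $a$ exactly when it can afford a \emph{schedule}, in which every vertex topples at rate $a$ with a phase of its own. If $\ell a$ is an integer, a pulse can travel around a cycle of length $\ell$ with each vertex waiting for the one before. Such a \emph{locked} cycle can run at rate $a$ and no faster. We interpolate between the events $\{\act\geq a\}$ and $\{\act>a\}$ by marking some cycles at random and forbidding them to be locked. Inequality \eqref{e.shift} then says that marking cycles outweighs adding a small density of chips.

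To prove it we use the method of essential enhancements of Aizenman and Grimmett \cite{AG}, which Taggi \cite{Taggi} has applied to activated random walks. The method calls for a local change that turns a pivotal chip into a pivotal mark. The difficulty is that at a pivotal chip the pile is critical, so a local change can set off an avalanche across the whole graph. We let this avalanche happen. We prescribe the phases on the cycle, solve a Dirichlet problem for all the other phases, and only afterwards decide how many chips the cycle should hold. A maximum principle shows that this number differs from the original by a bounded amount.

\section{Schedules}\label{s.schedules}

We begin with some standard facts. The monotonicity used here is known for charge density waves as the no-passing rule \cite{Middleton}.

\begin{lemma}\label{l.basics}
The activity is well defined, nondecreasing in $s$, and invariant under equivalence. Moreover $\act(2\deg-1-s)=1-\act(s)$.
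\end{lemma}

\begin{proof}
The sandpiles $s+\Delta u_k$ are bounded below by $\min(s,0)$ and have total $|s|$, so they form an eventually periodic sequence. If $P$ is a period, then for large $k$ the function $u_{k+P}-u_k$ is harmonic, hence constant. This constant is $P\act(s)$.

Suppose $s\leq s'$ and $u\leq u'$. If $u(x)<u'(x)$, then $\Phi_s(u)(x)\leq u'(x)$. If $u(x)=u'(x)$, then $\Delta u(x)\leq\Delta u'(x)$. In both cases $\Phi_s(u)(x)\leq\Phi_{s'}(u')(x)$. This proves monotonicity in $s$.

Since $\Phi_s$ is monotone and commutes with adding integer constants, $\Phi_s^k(v)/k\to\act(s)$ for every $v:V\to\Z$. Invariance now follows from $\Phi_{s+\Delta v}(u)=\Phi_s(u+v)-v$. Finally, at every step a vertex topples in the evolution of $2\deg-1-s$ if and only if it does not topple in the evolution of $s$.
\end{proof}

For $f:V\to\R$ and $0<\alpha\leq1$, define the \emph{demand}
\begin{equation}\label{e.demand}
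F^\alpha_f(x)=\sum_{y\sim x}\big\lceil f(x)-f(y)+\alpha\big\rceil.
\end{equation}
Think of $x$ as scheduled to topple each time $f(x)+\alpha k$ passes an integer. The next lemma is a formula of Collatz--Wielandt type, in the spirit of the theory of monotone homogeneous maps \cite{GG}.

\begin{lemma}\label{l.schedule}
We have $\act(s)\geq\alpha$ if and only if $s\geq F^\alpha_f$ for some $f:V\to\R$.
\end{lemma}

\begin{proof}
Suppose $s\geq F_f^\alpha$, and let $v_k=\lfloor f+\alpha k\rfloor$. Its increments in $k$ are $0$ or $1$. If $v_{k+1}(x)=v_k(x)+1$, then $v_k(x)\leq f(x)+\alpha(k+1)-1$, while $v_k(y)>f(y)+\alpha k-1$. Hence
\[ v_k(x)-v_k(y)\leq\lceil f(x)-f(y)+\alpha\rceil-1. \]
Summing over $y\sim x$ gives $s(x)+\Delta v_k(x)\geq\deg(x)$. Therefore $v_{k+1}\leq\Phi_s(v_k)$. By monotonicity $v_k\leq\Phi_s^k(v_0)$, so $\act(s)\geq\alpha$.

Conversely, let $\beta=\act(s)\geq\alpha$. The sequence $u_k-\beta k$ is periodic for $k\geq k_0$, say. Put $f(x)=\max_{k\geq k_0}(u_k(x)-\beta k)$, and choose $k>k_0$ attaining the maximum at $x$. Since $\beta>0$, we must have $u_k(x)=u_{k-1}(x)+1$. Also $u_{k-1}(y)\leq f(y)+\beta(k-1)$ for all $y$. Thus the integer $u_{k-1}(x)-u_{k-1}(y)+1$ is at least $f(x)-f(y)+\beta$. Because $x$ topples at this step,
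\[ s(x)\geq\sum_{y\sim x}\big(u_{k-1}(x)-u_{k-1}(y)+1\big)\geq F^\beta_f(x)\geq F_f^\alpha(x). \qedhere \]
\end{proof}

Each edge contributes at least $1$ to $|F_f^\alpha|$, since its two terms are integers with sum at least $2\alpha$. Together with the symmetry in Lemma~\ref{l.basics}, this recovers the familiar bounds
\begin{equation}\label{e.range}
\begin{aligned}
|s|<\#E&\ \Longrightarrow\ \act(s)=0,\\
|s|>3\#E-\#V&\ \Longrightarrow\ \act(s)=1.
\end{aligned}
\end{equation}

\subsection{Locked cycles}
From here to the end of \textsection\ref{s.shift} we are in the setting of Theorem~\ref{t.cycles}, and $a$ is fixed. For each vertex $x$, choose a cycle $C_x$ of length $\ell$ through $x$, with a direction. A \emph{phase function} is a function $f:V\to\ell^{-1}\Z$. We write $F_f=F_f^a$.

\begin{definition}
A phase function $f$ \emph{locks} the cycle $(x_0,\dots,x_{\ell-1})$ for $s$ if, for every $i$ modulo $\ell$,
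\[ s(x_i)=F_f(x_i)\qquad\text{and}\qquad f(x_i)-f(x_{i+1})+a\in\Z. \]
\end{definition}

\begin{definition}
Given $\omega\in\{0,1\}^V$, call $C_x$ \emph{marked} if $\omega(x)=1$. A \emph{schedule} for $(s,\omega)$ is a phase function $f$ that satisfies $s\geq F_f$ and locks no marked cycle for $s$. The pair $(s,\omega)$ is \emph{live} if it has a schedule.
\end{definition}

A schedule remains a schedule if we add chips, erase marks, or add to it a constant in $\ell^{-1}\Z$.

\begin{lemma}\label{l.sandwich}
For every $\omega$,
\[ \act(s)>a\ \Longrightarrow\ (s,\omega)\text{ is live}\ \Longrightarrow\ \act(s)\geq a. \]
\end{lemma}

\begin{proof}
The second implication is contained in Lemma~\ref{l.schedule}. For the first, let $\alpha=\act(s)>a$, choose $g:V\to\R$ with $s\geq F_g^\alpha$, and let $f=\lfloor\ell g\rfloor/\ell$. The number $f(x)-f(y)+a$ lies in $\ell^{-1}\Z$ and is less than $g(x)-g(y)+\alpha+1/\ell$. Therefore
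\begin{equation}\label{e.round}
\lceil f(x)-f(y)+a\rceil\leq\lceil g(x)-g(y)+\alpha\rceil,
\end{equation}
and $s\geq F_f$.

Suppose $f$ locks a cycle $(x_i)$. Then equality holds in \eqref{e.round} for $x=x_i$ and every neighbor $y$. Taking $y=x_{i+1}$ gives
\[ g(x_i)-g(x_{i+1})+\alpha\leq f(x_i)-f(x_{i+1})+a. \]
Summing around the cycle yields $\ell\alpha\leq\ell a$, a contradiction.
\end{proof}

\section{Planting a locked cycle}\label{s.plant}

The construction rests on the following maximum principle.

\begin{lemma}\label{l.compare}
\moniker{Comparison}
Let $g\leq f$ be phase functions.
\begin{enumerate}
\item[(a)] If $g(x)=f(x)$, then $F_f(x)\leq F_g(x)$.
\item[(b)] Suppose that $f$ locks a cycle $C$ for $s$, that $s\geq F_g$ on $C$, and that $g=f$ at some vertex of $C$. Then $g$ locks $C$ for $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds term by term in \eqref{e.demand}. For (b), suppose $g(x_i)=f(x_i)$. Then
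\[ s(x_i)=F_f(x_i)\leq F_g(x_i)\leq s(x_i), \]
so $F_g(x_i)=s(x_i)$ and the two demands at $x_i$ agree term by term. Since $f(x_i)-f(x_{i+1})+a$ is an integer,
\[ f(x_i)-f(x_{i+1})+a=\lceil g(x_i)-g(x_{i+1})+a\rceil\geq g(x_i)-g(x_{i+1})+a. \]
Hence $g(x_{i+1})=f(x_{i+1})$. Continuing around the cycle, we find that $g=f$ and $F_g=s$ on all of $C$.
\end{proof}

Let $U$ be a nonempty set of vertices that meets no marked cycle. A \emph{schedule off $U$} is a phase function $g$ that satisfies $s\geq F_g$ on $V-U$ and locks no marked cycle. This notion does not involve the values of $s$ on $U$.

\begin{lemma}\label{l.dirichlet}
\moniker{Dirichlet Problem}
Let $(s,\omega)$ be live, and let $\phi:U\to\ell^{-1}\Z$. The pointwise maximum of two schedules off $U$ is a schedule off $U$. Among the schedules off $U$ that are at most $\phi$ on $U$ there is a largest one, and it equals $\phi$ on $U$.
\end{lemma}

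\begin{proof}
The maximum of two schedules off $U$ meets the demand on $V-U$, by Lemma~\ref{l.compare}(a). If it locked a marked cycle, then one of the two would lock that cycle too, by Lemma~\ref{l.compare}(b).

The family in question is nonempty, since we can subtract a large constant from a schedule. Each member $g$ satisfies $-\Delta g\leq F_g\leq s$ on $V-U$. By the ordinary maximum principle, $g$ is at most the solution $w$ of $-\Delta w=s$ on $V-U$ with $w=\phi$ on $U$. The values of $g$ lie in a discrete set, and the family is closed under maxima, so it has a largest member. Raising that member to $\phi$ on $U$ gives another member, again by Lemma~\ref{l.compare}. So it already equals $\phi$ there.
\end{proof}

\begin{prop}\label{p.plant}
Let $x\in V$ and $C=C_x$, and suppose that no marked cycle meets $C$. Suppose that $(s,\omega)$ is live and $(s-\delta_x,\omega)$ is not. Then there is a sandpile $s'$, with
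\[ s'=s\ \text{ off }C,\qquad |s'(y)-s(y)|\leq2D-1\ \text{ for }y\in C, \]
such that $(s',\omega)$ is live and $(s',\omega+\delta_x)$ is not.
\end{prop}

\begin{proof}
Write $C=(x_0,\dots,x_{\ell-1})$ with $x_0=x$.

\smallskip
\emph{Step 1: the original phases.}
Let $f$ be the largest schedule off $\{x\}$ with $f(x)=0$. We claim that
\begin{equation}\label{e.slack}
0\leq s(y)-F_f(y)\leq D-1\qquad\text{for all }y\in C.
\end{equation}
Take a schedule $f_0$ for $(s,\omega)$ with $f_0(x)=0$. Then $f_0\leq f$, so $F_f(x)\leq F_{f_0}(x)\leq s(x)$. If $F_f(x)<s(x)$, then $f$ would be a schedule for $(s-\delta_x,\omega)$. Hence $F_f(x)=s(x)$.

Now let $y\in C-\{x\}$. Replacing $f$ by $f+\delta_y$ raises the demand at $y$ by $\deg(y)$. By Lemma~\ref{l.compare}, it raises no other demand and locks no marked cycle. Since $f$ is largest, $s(y)-F_f(y)<\deg(y)$. This proves \eqref{e.slack}.

\smallskip
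\emph{Step 2: the new phases.}
Let $\phi(x_i)$ be the unique element of $ia+\Z$ with
\[ f(x_i)-1<\phi(x_i)\leq f(x_i). \]
Then $\phi(x)=0$. Because $\ell a\in\Z$, we have $\phi(x_i)-\phi(x_{i+1})+a\in\Z$ for all $i$ modulo $\ell$. Let $f'$ be the largest schedule off $C$ with $f'=\phi$ on $C$. We claim that
\begin{equation}\label{e.close}
f-1\leq f'\leq f\qquad\text{on all of }V.
\end{equation}
The lower bound holds because $f-1$ is a schedule off $C$ that is at most $\phi$ on $C$.

For the upper bound, consider $\max(f,f')$. It is a schedule off $C$ by Lemma~\ref{l.dirichlet}. On $C$ it agrees with $f$, so it meets the demand there as well, by Lemma~\ref{l.compare}(a). Thus it is a schedule off $\{x\}$ that vanishes at $x$, and hence it is at most $f$.

\smallskip
\emph{Step 3: the new sandpile.}
Define $s'=F_{f'}$ on $C$ and $s'=s$ elsewhere. By \eqref{e.close}, each term of $F_{f'}$ is within $1$ of the corresponding term of $F_f$. With \eqref{e.slack}, this gives $|s'(y)-s(y)|\leq2D-1$ for $y\in C$. By construction $f'$ is a schedule for $(s',\omega)$, and it locks $C$ for $s'$.

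Suppose that $g$ is a schedule for $(s',\omega+\delta_x)$. Add a constant to $g$ so that $\max_C(g-\phi)=0$. Then $g$ is a schedule off $C$ for $(s,\omega)$ and is at most $\phi$ on $C$. Therefore $g\leq f'$ everywhere, with equality at some vertex of $C$. By Lemma~\ref{l.compare}(b), $g$ locks $C$ for $s'$. But $C$ is marked in $\omega+\delta_x$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{t.cycles}}\label{s.shift}

Let $M_x=\{y : C_y\cap C_x\neq\emptyset\}$ and $m=\max_x\#M_x$. Note that $y\in M_x$ if and only if $x\in M_y$. Every $y\in M_x$ is within distance $\ell$ of $x$, so $m\leq D^{\ell+1}$. We will prove \eqref{e.shift} with
\begin{equation}\label{e.constant}
c=\frac1{3K},\qquad K=m\,6^m\,(4D+1)^\ell\,\rho^{-2D\ell}.
\end{equation}

Let the marks $\omega(x)$ be i.i.d.\ Bernoulli$(\theta)$, independent of the sandpile, and put
\[ P(\lambda,\theta)=\PP\{(s_\lambda,\omega)\text{ is live}\}. \]
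Say that the \emph{chip at $x$ is pivotal} for $(\eta,\omega)$ if $(\eta+\delta_x,\omega)$ is live and $(\eta,\omega)$ is not. Say that the \emph{mark at $y$ is pivotal} if the pair is live when $\omega(y)$ is set to $0$ but not when it is set to $1$. Let $I_x$ and $J_y$ be the probabilities of these two events for $(s_\lambda,\omega)$. By the Poisson and Bernoulli versions of Russo's formula,
\begin{equation}\label{e.russo}
\frac{\partial P}{\partial\lambda}=\sum_xI_x,\qquad -\frac{\partial P}{\partial\theta}=\sum_yJ_y.
\end{equation}

\begin{lemma}\label{l.pivotal}
For $\lambda\geq0$ and $\frac13\leq\theta\leq\frac23$, we have $\sum_xI_x\leq K\sum_yJ_y$.
\end{lemma}

\begin{proof}
Suppose that the chip at $x$ is pivotal for $(\eta,\omega)$. Erase the marks in $M_x$ one at a time. If $\eta$ becomes live at some step, then the mark erased at that step is pivotal. Otherwise we reach a marking in which no marked cycle meets $C_x$ and the chip at $x$ is still pivotal. Then Proposition~\ref{p.plant}, applied to $s=\eta+\delta_x$, gives a sandpile for which the mark at $x$ is pivotal.

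In either case there are
\begin{itemize}
\item a function $\psi:V\to\{-2D,\dots,2D\}$ supported on $C_x$,
\item a pattern $\sigma\in\{0,1\}^{M_x}$, and
\item a vertex $y\in M_x$,
\end{itemize}
such that the mark at $y$ is pivotal for $(\eta+\psi,\omega^\sigma)$. Here $\omega^\sigma$ agrees with $\sigma$ on $M_x$ and with $\omega$ elsewhere.

Fix $\psi$, $\sigma$ and $y$. The sandpile $s_\lambda$ is $\rho$-tolerant, and the pattern $\sigma$ has probability at least $3^{-m}$. So
\[ \PP\{\text{the mark at $y$ is pivotal for }(s_\lambda+\psi,\omega^\sigma)\}\leq\rho^{-2D\ell}\,3^m\,J_y. \]
There are $(4D+1)^\ell$ choices of $\psi$ and at most $2^m$ choices of $\sigma$. Hence $I_x\leq(K/m)\sum_{y\in M_x}J_y$. Now sum over $x$.
\end{proof}

By \eqref{e.russo} and Lemma~\ref{l.pivotal}, the function
\[ \theta\mapsto P\big(\lambda+(\theta-\tfrac13)/K,\ \theta\big) \]
is nonincreasing on $[\frac13,\frac23]$. Using Lemma~\ref{l.sandwich} at both ends,
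\[ \PP\{\act(s_{\lambda+c})>a\}\leq P(\lambda+c,\tfrac23)\leq P(\lambda,\tfrac13)\leq\PP\{\act(s_\lambda)\geq a\}. \]
This is \eqref{e.shift}.

For the last assertion of the theorem, write $H(\lambda)=\PP\{\act(s_\lambda)\geq a\}$ and $H^+(\lambda)=\PP\{\act(s_\lambda)>a\}$. By \eqref{e.shift} and monotonicity, $H^+(\lambda)\leq H(\max(\lambda-c,0))$. Therefore, for $\Lambda>c$,
\[ \int_0^\Lambda(H-H^+)\,d\lambda\geq\int_{\Lambda-c}^\Lambda H\,d\lambda-cH(0). \]
As $\Lambda\to\infty$, the left side tends to the expected length in question. The right side tends to $c(1-H(0))$, because $H(\lambda)\to1$ by \eqref{e.range}. \qed

\section{A sharp threshold theorem}\label{s.sharp}

Theorem~\ref{t.cycles} gives stairs of positive expected length. To see them with probability close to one, we show that their endpoints are concentrated. Throughout this section $G=\Z_N^d$, $n=N^d$, and $s_0$ is given by \eqref{e.initial}.

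\begin{prop}\label{p.sharp}
Fix $\Lambda,L>0$. The following holds for all sufficiently large $N$. Let $\cB$ be any increasing set of sandpiles that is invariant under translations and under equivalence, and let $P(\lambda)=\PP(s_\lambda\in\cB)$. Then
\[ P'(\lambda)\geq L\,P(\lambda)\big(1-P(\lambda)\big)-\frac1n\qquad\text{for all }\lambda\in[0,\Lambda]. \]
\end{prop}

For bounded variables, translation invariance alone would give a sharp threshold, as in Friedgut and Kalai \cite{FK}. With exponential tails it does not: the event that some site holds more than $\log n/\log(1/\rho)$ chips is a counterexample. Invariance under equivalence excludes such events, because a tall pile can be toppled outward in many ways at no cost in probability.

Let $\mu$ be the law of $s_\lambda(0)$. Then $\mu(j)$ is a constant multiple of $\EE\rho^{|j-X|}$, where $X$ is $h(0)$ plus an independent Poisson$(\lambda)$ variable. Since $\EE\rho^{-|X|}$ is bounded for $\lambda\in[0,\Lambda]$, there is a constant $\gamma>0$ such that for these $\lambda$ and all $j\in\Z$,
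\begin{equation}\label{e.tails}
\gamma\rho^{|j|}\leq\mu(j)\leq\gamma^{-1}\rho^{|j|},\qquad \mu(j\pm1)\geq\rho\,\mu(j).
\end{equation}
Below, constants may depend on $d$, $\rho$, $\Lambda$ and the law of $h(0)$. We abbreviate $s=s_\lambda$.

\begin{lemma}\label{l.tall}
\moniker{No Tall Piles}
Let $\eps>0$. For all sufficiently large $N$, every $\lambda\in[0,\Lambda]$, and every set $B$ of sandpiles that is invariant under equivalence,
\[ \EE\big[\,|s(0)|\,\one\{s\in B\}\big]\leq\eps\,(\log n)\,\PP(s\in B)+n^{-2}. \]
\end{lemma}

\begin{proof}
Fix an integer $k$, to be chosen later, and let $N>2k+1$. For $1\leq i\leq k$ let
\[ Q_i=\{y:\|y\|_\infty<i\},\qquad S_i=\{y:\|y\|_\infty=i\}. \]
Let $g_i$ vanish off $Q_i$ and solve $\Delta g_i=-\delta_0$ on $Q_i$. It is nonnegative and takes rational values. Choose a positive integer $b=b(k,d)$ such that all the functions $w_i=bg_i$ are integer valued. Then
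\[ \Delta w_i=-b\delta_0+\nu_i, \]
where $\nu_i\geq0$ is supported on $S_i$ and has total mass $b$.

Fix $i$, and partition the sandpiles into \emph{lines} $\{\eta+j\Delta w_i : j\in\Z\}$. The set $B$ is a union of lines. Write $W(\eta)=\PP(s=\eta)$. If $\eta(0)\geq0$ and $0\leq j\leq\eta(0)/b$, then \eqref{e.tails} gives
\[ \frac{W(\eta+j\Delta w_i)}{W(\eta)}\geq\frac{\mu(\eta(0)-jb)}{\mu(\eta(0))}\,\rho^{jb}\geq\gamma^2. \]
If $\eta(0)<0$, the same bound holds for $\eta(0)/b\leq j\leq0$. So the line $\Gamma$ through $\eta$ satisfies
\begin{equation}\label{e.line}
|\eta(0)|\,W(\eta)\leq b\gamma^{-2}\,\PP(s\in\Gamma).
\end{equation}

Let $Y_i(\eta)=\sum_{y\in S_i}|\eta(y)|$. Each step along a line changes $\sum_{y\in S_i}\eta(y)$ by $b$. Hence at most $2r/b+1$ points of a line have $Y_i\leq r$. Summing \eqref{e.line} over these points, and then over the lines in $B$, gives
\begin{equation}\label{e.onesphere}
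\EE\big[\,|s(0)|\,\one\{s\in B,\ Y_i(s)\leq r\}\big]\leq\gamma^{-2}(2r+b)\,\PP(s\in B).
\end{equation}

Put $R=6\log n/\log(1/\rho)$ and $Y=Y_1(s)+\dots+Y_k(s)$. If $Y\leq R$, then $Y_i(s)\leq2R/k$ for at least half of the indices $i$. Averaging \eqref{e.onesphere} over $i$,
\[ \EE\big[\,|s(0)|\,\one\{s\in B,\ Y\leq R\}\big]\leq2\gamma^{-2}\Big(\frac{4R}{k}+b\Big)\PP(s\in B). \]
The right side is at most $\eps(\log n)\PP(s\in B)$ if we take first $k$ and then $N$ large.

Finally, $Y$ is independent of $s(0)$, and $\EE\rho^{-Y/2}$ is bounded in terms of $k$ by \eqref{e.tails}. By Markov's inequality,
\[ \EE\big[\,|s(0)|\,\one\{Y>R\}\big]=O_k(\rho^{R/2})=O_k(n^{-3}), \]
which is less than $n^{-2}$ for large $N$.
\end{proof}

We also use the inequality of Kahn, Kalai and Linial \cite{KKL}, in the following form \cite{Talagrand}. For an event of probability $P$ determined by independent fair bits, let $\iota_j$ be the probability that flipping bit $j$ changes whether the event occurs. Then
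\begin{equation}\label{e.kkl}
\sum_j\iota_j\geq c_0\,P(1-P)\,\log\frac1{\max_j\iota_j},
\end{equation}
where $c_0>0$ is an absolute constant. The inequality is dimension free and holds for countably many bits. We apply it by encoding each height in binary, as in \cite{BKKKL,Keller}.

\begin{proof}[Proof of Proposition~\ref{p.sharp}]
Let $B=\{\eta : \eta\notin\cB,\ \eta+\delta_0\in\cB\}$. This set is invariant under equivalence. By Russo's formula and translation invariance,
\[ P'(\lambda)=n\,\PP(s\in B). \]

Write each $s(x)$ as a fixed nondecreasing function of a uniform variable $U_x\in[0,1]$. The binary digits of the $U_x$ are independent fair bits. Let $J$ be the sum of $\iota_j$ over the digits of one $U_x$. By symmetry, $J$ does not depend on $x$. Then \eqref{e.kkl} gives $nJ\geq c_0P(1-P)\log(1/J)$. Considering separately the cases $J\geq n^{-1/2}$ and $J<n^{-1/2}$, we obtain
\begin{equation}\label{e.Jlower}
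J\geq c_1P(1-P)\frac{\log n}{n}.
\end{equation}

To bound $J$ from above, condition on the heights at all sites other than $0$. The event $\{s\in\cB\}$ becomes $\{s(0)>t\}$ for some $t\in\Z\cup\{\pm\infty\}$. If $t$ is infinite, then no digit of $U_0$ matters. If $t$ is finite, then by \eqref{e.tails} this event or its complement has conditional probability $\pi=O(\rho^{|t|})$. Flipping the $j$th digit moves $U_0$ by $2^{-j}$, so it changes the outcome with conditional probability at most $2\min(2^{-j},\pi)$. The sum over $j$ is
\[ O\big((1+|t|)\rho^{|t|}\big)=O\big((1+|t|)\mu(t)\big). \]
The event $\{s(0)=t\}$ is exactly $\{s\in B\}$. Taking expectations and applying Lemma~\ref{l.tall},
\begin{align*}
J&\leq C_1\,\EE\big[(1+|s(0)|)\one\{s\in B\}\big]\\
&\leq C_1\big(2\eps(\log n)\,\PP(s\in B)+n^{-2}\big)
\end{align*}
for large $N$. The constants $c_1$ and $C_1$ do not depend on $\eps$. Comparing with \eqref{e.Jlower} and choosing $\eps=c_1/(2C_1L)$ completes the proof.
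\end{proof}

\section{Proof of Theorem~\ref{t.main} and its corollaries}

For rational $a\in(0,1)$, define the median endpoints of the stair of height $a$:
\begin{align*}
l_N(a)&=\inf\{\zeta\geq\zeta_0 : \PP(A_N(\zeta)\geq a)\geq\tfrac12\},\\
r_N(a)&=\inf\{\zeta\geq\zeta_0 : \PP(A_N(\zeta)>a)\geq\tfrac12\}.
\end{align*}
By \eqref{e.range} and the law of large numbers, both lie in $[d-o(1),\,3d-1+o(1)]$. In particular they exceed $\zeta_0$ for large $N$. If $a<a'$, then $r_N(a)\leq l_N(a')$.

Proposition~\ref{p.sharp} applies to the sets $\{\act\geq a\}$ and $\{\act>a\}$, by Lemma~\ref{l.basics}. Since $L$ is arbitrary, it shows that for every $\eps>0$ the probability of either set passes from $\eps$ to $1-\eps$ in a window of densities of length $o(1)$. Hence for each fixed $0<\delta<d-\zeta_0$, with probability tending to one,
\begin{equation}\label{e.endpoints}
\begin{aligned}
A_N(l_N(a)-\delta)&<a\leq A_N(l_N(a)+\delta),\\
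A_N(r_N(a)-\delta)&\leq a<A_N(r_N(a)+\delta).
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $a=p/q$ with $0<p<q$, and let $N>2q$. The boundary of the rectangle $\{0,\dots,q-1\}\times\{0,1\}$ in the first two coordinates is a cycle of length $\ell=2q$. Let $C_x$ be its translate by $x$. Then $m\leq6q$ and $D=2d$, so the constant \eqref{e.constant} satisfies $c\geq2e^{-Cq}$ for some $C=C(d,\rho)$.

If $\zeta_0\leq\zeta<l_N(a)$, then \eqref{e.shift} gives $\PP(A_N(\zeta+c)>a)<\frac12$. Therefore
\begin{equation}\label{e.width}
r_N(a)\geq l_N(a)+2e^{-Cq}
\end{equation}
for all large $N$. Let $I_N$ be the closed interval of length $e^{-Cq}$ centered at $l_N(a)+e^{-Cq}$. Part (a) follows from \eqref{e.endpoints}, \eqref{e.width} and the monotonicity of $A_N$.

For part (b), use a diagonal argument to pass to a subsequence along which $l_N(a)\to l(a)$ and $r_N(a)\to r(a)$ for every rational $a\in(0,1)$. The limits lie in $[d,3d-1]$, and for rationals $a<a'$,
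\[ l(a)<r(a)<l(a'). \]
The first inequality is \eqref{e.width}. The second is strict because there is another stair between $a$ and $a'$. Define
\[ \cA(\zeta)=\sup\{a\in\mathbb{Q}\cap(0,1) : l(a)\leq\zeta\},\qquad\sup\emptyset=0. \]
This function is nondecreasing. It equals $0$ for $\zeta\leq d$, equals $1$ for $\zeta\geq3d-1$, and equals $a$ on $[l(a),r(a)]$. Its range is dense in $[0,1]$, so it is continuous. On any interval of densities it is either constant or takes every value in some open interval, and in the latter case the interval contains a whole stair. Thus $\cA$ is locally constant on a dense open set.

It remains to prove convergence. Fix $\zeta$ and a rational $a\in(0,1)$. If $a<\cA(\zeta)$, then $l(a)<\zeta$, so $\PP(A_N(\zeta)\geq a)\to1$ by \eqref{e.endpoints}. If $a>\cA(\zeta)$, then $l(a)>\zeta$, so $\PP(A_N(\zeta)\geq a)\to0$. Hence $A_N(\zeta)\to\cA(\zeta)$ in probability. The convergence is uniform in $\zeta$, because each $A_N$ is nondecreasing and bounded by $1$, while $\cA$ is continuous and eventually equal to $1$.
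\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.continuous}]
Apply Theorem~\ref{t.main}(a) with $p=1$. On the event described there, the threshold density $\zeta_0+\tau$ is at most the left endpoint of $I_N$. So $\zeta_0+\tau+e^{-Cq}$ is at most the right endpoint, where the activity is $1/q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.selfaverage}]
Along any subsequence given by Theorem~\ref{t.main}(b), bounded convergence shows that $\EE A_N\to\cA$ uniformly. Every sequence of sizes has such a subsequence.
\end{proof}

\section{Removing the noise and the subsequences}

Two steps remain for a complete proof of Conjecture~\ref{c.bcfv}.

The first is to allow $\rho=0$, so that the pile is purely Poisson. Sections~\ref{s.schedules} and~\ref{s.plant} are deterministic and apply unchanged. The trouble is in Lemma~\ref{l.pivotal}: planting a cycle may require removing chips from empty sites, or adding them to very tall ones. One would need to know that pivotal chips are not concentrated in such atypical places.

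The second is to show that the endpoints $l_N(a)$ and $r_N(a)$ converge. The corresponding statement for the threshold density was conjectured by Fey, Levine and Wilson \cite{FLW}.

We also do not know whether the rational stairs have full Lebesgue measure, or whether the stair of height zero ends exactly at the threshold density. Both questions ask for upper bounds on the widths of stairs, which our method does not provide.

\begin{thebibliography}{99}

\bibitem{AG} M. Aizenman and G. Grimmett, Strict monotonicity for critical points in percolation and ferromagnetic models, \emph{J. Stat. Phys.} 63 (1991).

\bibitem{BCFV} F. Bagnoli, F. Cecconi, A. Flammini and A. Vespignani, Short-period attractors and non-ergodic behavior in the deterministic fixed-energy sandpile model, \emph{Europhys. Lett.} 63 (2003), 512--518.

\bibitem{BG} J. Bitar and E. Goles, Parallel chip firing games on graphs, \emph{Theoret. Comput. Sci.} 92 (1992).

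\bibitem{BKKKL} J. Bourgain, J. Kahn, G. Kalai, Y. Katznelson and N. Linial, The influence of variables in product spaces, \emph{Israel J. Math.} 77 (1992).

\bibitem{DA} L. Dall'Asta, Exact solution of the one-dimensional deterministic fixed-energy sandpile, \emph{Phys. Rev. Lett.} 96 (2006).

\bibitem{FLW} A. Fey, L. Levine and D. B. Wilson, The approach to criticality in sandpiles, \emph{Phys. Rev. E} 82 (2010). arXiv:1001.3401.

\bibitem{FK} E. Friedgut and G. Kalai, Every monotone graph property has a sharp threshold, \emph{Proc. Amer. Math. Soc.} 124 (1996).

\bibitem{GG} S. Gaubert and J. Gunawardena, The Perron--Frobenius theorem for homogeneous, monotone functions, \emph{Trans. Amer. Math. Soc.} 356 (2004).

\bibitem{KKL} J. Kahn, G. Kalai and N. Linial, The influence of variables on Boolean functions, \emph{Proc. 29th FOCS} (1988).

\bibitem{Keller} N. Keller, On the influences of variables on Boolean functions in product spaces, \emph{Combin. Probab. Comput.} 20 (2011).

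\bibitem{KLT} V. Kiss, L. Levine and L. T\'othm\'er\'esz, The devil's staircase for chip-firing on random graphs and on graphons, \emph{Random Structures Algorithms} 66 (2025). arXiv:2004.13104.

\bibitem{L11} L. Levine, Parallel chip-firing on the complete graph: devil's staircase and Poincar\'e rotation number, \emph{Ergodic Theory Dynam. Systems} 31 (2011). arXiv:0811.2800.

\bibitem{L15} L. Levine, Threshold state and a conjecture of Poghosyan, Poghosyan, Priezzhev and Ruelle, \emph{Comm. Math. Phys.} 335 (2015). arXiv:1402.3283.

\bibitem{Middleton} A. A. Middleton, Asymptotic uniqueness of the sliding state for charge-density waves, \emph{Phys. Rev. Lett.} 68 (1992).

\bibitem{MBLS} A. A. Middleton, O. Biham, P. B. Littlewood and P. Sibani, Complete mode locking in models of charge-density waves, \emph{Phys. Rev. Lett.} 68 (1992), 1586.

\bibitem{Taggi} L. Taggi, Essential enhancements in Abelian networks: continuity and uniform strict monotonicity, \emph{Ann. Probab.} 51 (2023).

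\bibitem{Talagrand} M. Talagrand, On Russo's approximate zero-one law, \emph{Ann. Probab.} 22 (1994).

\bibitem{WL} D. Wang and N. Lannan, All parallel chip-firing games with $2|E|-|V|<|\sigma|<2|E|$ have period $2$, preprint (2026). arXiv:2608.04153.

\end{thebibliography}

\end{document}
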